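\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Roll-up into logarithmic spirals]{Roll-up of straight vortex sheets into logarithmic spirals}
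\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The logarithmic spiral vortex sheets of Prandtl and Alexander solve the 2D incompressible Euler equations, but they are spirals at all times, they have infinite circulation, and they have no limit at the initial time. We prove that such a spiral can be created by the flow. We construct a nonnegative, compactly supported vortex sheet which initially consists of three straight segments and which, at every small positive time, is asymptotic at its centre to Alexander's three-branched spiral. It solves the Birkhoff-Rott equation, and its velocity is a bounded weak solution of the Euler equations in Delort's class. Every sufficiently loosely wound three-branched Alexander spiral arises in this way. We also show that, for $M=3$ and for all $M\geq5$, every sufficiently loosely wound Alexander spiral with $M$ branches is the long-time limit of a self-similar solution issued from $M$ straight rays. These are the same power-law data that roll up into Kaden's algebraic spirals when the exponent is fixed and $M$ is large. The proof uses a reduction to a logistic equation and a frequency decomposition along the scaling group.
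\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations in the plane,
\begin{equation}\label{euler}
\p_t v+v\cdot\nabla v+\nabla \mathsf{p}=0,\qquad \operatorname{div}v=0,
\end{equation}
when the vorticity $\omega=\operatorname{curl}v$ is carried by curves. A \emph{weak solution} on $[0,T]$ is a divergence-free field $v\in C([0,T];L^2_{\rm loc})$ that satisfies \eqref{euler} when tested against divergence-free fields in $C_c^\infty(\R^2\times(0,T))$. We identify $\R^2$ with $\C$ and write $z^*$ for the conjugate of $z$.

\begin{definition}[Symmetric vortex sheets]
An \emph{$M$-fold vortex sheet} is a family of curves $Z_k=\ee^{2\pi ik/M}Z(\Gamma,t)$, $0\le k<M$, parametrized by the circulation $\Gamma\in(0,\Gamma_1)$, where $\Gamma_1\le\infty$. Its vorticity $\omega(t)$ is the sum of the images of $\mathrm d\Gamma$ under the maps $Z_k(\cdot,t)$, and its velocity is
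\begin{equation}\label{bs}
v^*(z,t)\coloneqq\frac1{2\pi i}\int_0^{\Gamma_1}\sum_{k=0}^{M-1}\frac{\mathrm d\Gamma}{z-Z_k(\Gamma,t)}.
\end{equation}
It solves the \emph{Birkhoff-Rott equation} if
\begin{equation}\label{br}
\p_tZ^*(\Gamma,t)=\frac1{2\pi i}\,\pv\int_0^{\Gamma_1}\sum_{k=0}^{M-1}\frac{\mathrm d\Gamma'}{Z(\Gamma,t)-Z_k(\Gamma',t)}.
\end{equation}
\end{definition}

The spirals of Prandtl \cite{prandtl} ($M=1$) and Alexander \cite{alexander} are the sheets
\begin{equation}\label{alex}
Z_{\rm A}(\Gamma,t)\coloneqq\ee^{i\theta_0}\,t^\mu\left(\frac{\Gamma}{g\,t^{2\mu-1}}\right)^{\frac{a+i}{2a}},\qquad \Gamma,t>0,
\end{equation}
where $a,g>0$ and $\mu,\theta_0\in\R$. Each branch is a rotation of the curve $r=\ee^{a\theta}$. Cie\'slak, Kokocki and O\.za\'nski \cite{cko} proved that \eqref{alex} is the vorticity of a weak solution, with an explicit velocity, exactly when
\begin{equation}\label{constraint}
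a^2+1-2\mu+2a\mu i=-2a^2g\coth(\pi A/M),\qquad A\coloneqq-\frac{2ai}{a+i}.
\end{equation}
Given $M$ and $a$, this determines $g$ and $\mu$ (see Proposition~\ref{prop_mu}).

Prandtl proposed his spiral as a model of a sheet that rolls up. However, \eqref{alex} does not describe the formation of a spiral: its shape never changes, and the circulation $Mgr^2/t$ in the disc of radius $r$ diverges as $t\to0$. This leaves open whether a logarithmic spiral can develop from a straight sheet. Our main result shows that it can.

We write $Z=\widetilde Z(1+O_1(\delta))$ if $|\ln(Z/\widetilde Z)|+|\Gamma\p_\Gamma\ln(Z/\widetilde Z)|\le C\delta$ with $C$ independent of $\Gamma$ and $t$. We fix $\alpha\in(0,1)$ and set
\[
\lambda\coloneqq2-\frac1\mu,\qquad \zeta\coloneqq\frac{\Gamma^{1/(2\mu-1)}}{t}.
\]

\begin{theorem}[Main result]\label{thm_main}
There exists $a_0>0$ with the following property. Let $a\ge a_0$, and let $g,\mu$ satisfy \eqref{constraint} with $M=3$. Then there exist $T,\Gamma_1\in(0,\infty)$, $\theta_0\in\R$, and a three-fold vortex sheet $Z$ which solves \eqref{br} on $[0,T]$ and whose velocity is a bounded weak solution of \eqref{euler}, such that:
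\begin{enumerate}
\item[(i)] The initial sheet consists of three straight segments. More precisely, $Z(\cdot,0)$ is an increasing map onto a bounded interval $(0,r_1)\subset\R$. The strength $\gamma_0=\mathrm d\Gamma/\mathrm dr$ is continuous and positive, it vanishes at both ends, and
\[
\gamma_0(r)=\lambda r^{1-1/\mu}\big(1+O(r^{1/2})\big)\qquad\text{as }r\to0.
\]
\item[(ii)] For each $t\in[0,T]$ the branches are disjoint bounded graphs over the radius, of class $C^{1,\alpha}$ away from the origin.
\item[(iii)] For each $t\in(0,T]$ the core of the sheet is Alexander's spiral \eqref{alex}:
\[
Z(\Gamma,t)=Z_{\rm A}(\Gamma,t)\big(1+O_1(\zeta)\big)\qquad\text{for }0<\Gamma\le t^{2\mu-1}/8.
\]
\end{enumerate}
\end{theorem}

Here $\mu$ is large and positive, so $\zeta\to0$ as $\Gamma\to0$. In particular, each branch makes infinitely many turns as soon as $t>0$. The vorticity is a nonnegative, compactly supported measure in $H^{-1}$, so the solution belongs to the class of Delort \cite{delort}.

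Since $Z(\cdot,0)$ is real, the formula $Z(\Gamma,-t)\coloneqq Z(\Gamma,t)^*$ extends the solution to $[-T,T]$. Thus a logarithmic spiral can also straighten in finite time, with bounded velocity, and then wind up in the opposite sense. For the exact spirals, in contrast, time reversal leads to blow-up of the local energy \cite{cko}.

We deduce Theorem~\ref{thm_main} from a result on self-similar sheets, in which the initial data are explicit and the number of branches may be larger.

\begin{theorem}[Self-similar roll-up]\label{thm_ss}
Let $M=3$ or $M\ge5$. There exists $a_0>0$ such that, if $a\ge a_0$ and $g,\mu$ satisfy \eqref{constraint}, then \eqref{br} has an $M$-fold solution of the form $Z(\Gamma,t)=t^\mu Z(t^{1-2\mu}\Gamma,1)$, $\Gamma,t>0$, with initial datum
\begin{equation}\label{rays}
Z(\Gamma,0)=\Gamma^{1/\lambda}.
\end{equation}
Its velocity is a global weak solution of \eqref{euler}. For $t>0$ the branches are of class $C^2$ away from the origin, and $|Z|$ and $\arg Z$ are strictly increasing in $\Gamma$. Moreover, for some $\theta_0$,
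\begin{equation}\label{asymp}
Z=\Gamma^{1/\lambda}\big(1+O_1(1/\zeta)\big)\quad\text{for }\zeta\ge1,\qquad
Z=Z_{\rm A}\big(1+O_1(\zeta)\big)\quad\text{for }\zeta\le1.
\end{equation}
\end{theorem}

In all cases $Z/Z_{\rm A}\to1$ as $t\to\infty$. For $M=3$ the spiral occupies the core at each positive time. For $M\ge5$ we have $\mu<0$, and the spiral moves in from infinity.

The special role of three branches is dictated by \eqref{constraint}. For a self-similar sheet with $\mu>0$, the initial circulation is proportional to $r^{2-1/\mu}$, and so it can vanish at the centre only if $\mu>1/2$. For $\mu<0$ the centre of the profile describes the initial datum itself. Hence a symmetric self-similar roll-up can have \eqref{alex} as its core only if $\mu>1/2$.

\begin{proposition}[Exponents of Alexander's spirals]\label{prop_mu}
For each $M\ge1$ and $a>0$ there is exactly one real pair $(g,\mu)$ satisfying \eqref{constraint}, and $g>0$. If $M\neq3$ then $\mu<1/2$. If $M=3$ or $M\ge5$ then $\mu$ is strictly monotone for large $a$, and $\mu/a^2$ has a limit as $a\to\infty$. This limit is positive for $M=3$ and negative for $M\ge5$.
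\end{proposition}

The proposition is elementary, and the range of $\mu$ was already discussed in \cite{alexander}. We verify it in the Appendix.

Our results have the following limitations. They require $a$ to be large. In Theorem~\ref{thm_main} the initial shape is prescribed, whereas $\gamma_0$ is produced by the proof as a small correction of a cut-off power law. Finally, we make no claim of uniqueness or stability.

\subsection{Historical background}

After the work of Prandtl and Alexander, logarithmic spirals were studied through the Birkhoff-Rott equation by Kambe \cite{kambe} and by Elling and Gnann \cite{eg}. They were justified as weak solutions in \cite{cko}. Nonsymmetric spirals and linear instability are treated in \cite{cko2,cko3}. Jeong and Said \cite{js} developed a well-posedness theory for all vorticities that are invariant under a spiral group, building on Elgindi and Jeong \cite{ej}; see also Cho \cite{cho}. In these works the spiral is present from the start.

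The roll-up of straight sheets has instead been associated with the algebraic spiral $r\sim\theta^{-\mu}$ of Kaden \cite{kaden}, in agreement with the computations in \cite{pullin,pp}. Algebraic spirals with distributed vorticity were constructed by Elling \cite{elling}, by Shao, Wei and Zhang \cite{swz1}, and by Choi \cite{choi1}. Self-similar weak solutions for large homogeneous data were recently obtained in \cite{choi2,hqsz}. These two results concern vorticities that are functions, and neither they nor Delort's theorem determine the shape of a sheet.

The equation \eqref{br} is elliptic in space-time, and sufficiently regular solutions with nonvanishing strength are analytic \cite{lebeau,wu}. Duchon and Robert \cite{dr} used this ellipticity to construct solutions near the flat sheet, prescribing half of the initial data and integrating the growing modes backward in time. We borrow this idea in Section~\ref{sec_loc}.

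\subsection{The work of Shao, Wei and Zhang}

The closest earlier result is \cite{swz2}. It states that, for each $\mu>1/2$ and all sufficiently large $M$ (depending on $\mu$), the rays \eqref{rays} give rise to a self-similar solution of \eqref{br} with an algebraic core. These solutions have infinite circulation. The authors conjecture that their theorem holds for every $M\ge2$. They also remark that logarithmic spirals have no simple relation to initial value problems, and that, being chord-arc curves, they are excluded by Wu's theorem \cite{wu} as a description of a sheet after a singularity.

Theorem~\ref{thm_ss} treats the same data, up to a constant factor in the strength, for $M=3$ and large $\mu$. The solution that we find has a logarithmic core, which winds in the sense opposite to Kaden's. Theorem~\ref{thm_main} then removes the infinite circulation. There is no conflict with \cite{wu}, because the strength of our sheets vanishes at the centre.

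\subsection{Ideas of the proof}

We describe the mechanism heuristically. The rays \eqref{rays} start to turn with angular velocity $\frac\lambda2\cot(\pi\lambda/M)\,r^{-1/\mu}$. For $M=3$ and $\lambda$ close to $2$ this is negative, although the vorticity is positive. The inner part turns fastest, and so the sheet bends in the same sense as \eqref{alex}. The bent sheet induces an outward velocity on itself, which lowers the ratio $\Gamma/r^2$ and slows down the rotation. For large $|\mu|$ this feedback is described by a logistic equation. Its two equilibria are the straight sheet and Alexander's spiral, and Theorem~\ref{thm_ss} is obtained from the orbit that joins them.

Cutting off the rays is more delicate, since the perturbation reaches all scales of the core at once. Because of the Kelvin-Helmholtz instability, half of the high frequencies must be integrated backward in time. The low frequencies, on the other hand, have to be integrated forward if the correction is to decay at the centre. We separate the two regimes by a frequency cutoff along the orbits of the scaling group, which commutes exactly with the linearized equation. The low frequencies lose a small power of $r$. This loss is recovered from the quadratic terms and from the decay of the error caused by the cutoff.

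The paper is organized as follows. Section~\ref{sec_prelim} rewrites \eqref{br} in logarithmic coordinates, estimates the singular integral, and shows that our sheets give weak solutions. We prove Theorem~\ref{thm_ss} in Section~\ref{sec_ss} and Theorem~\ref{thm_main} in Section~\ref{sec_loc}.

\section{Preliminaries}\label{sec_prelim}

From now on $M\ge3$ and $|\mu|\ge10$, so that $|\lambda-2|\le1/10$. Constants $C,c>0$ depend only on $M$, $\alpha$ and fixed cutoff functions. Constants $C_\mu$ may also depend on $\mu$.

\subsection{Logarithmic coordinates}

We let $\chi$ be either identically $1$, or a fixed smooth function with values in $[0,1]$ that equals $1$ on $(-\infty,-1]$, is positive on $(-1,0)$, and vanishes on $[0,\infty)$. We label the sheet by $\sigma\in\R$, where
\[
\Gamma(\sigma)\coloneqq\int_{-\infty}^\sigma\lambda\ee^{\lambda\sigma'}\chi(\sigma')\dd\sigma',\qquad Z=\ee^{\sigma+Y(\sigma,t)}.
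\]
For a function $h$ on $\R$ we write
\[
s\coloneqq\sigma'-\sigma,\qquad \av h(\sigma,\sigma')\coloneqq\int_0^1h(\sigma+\tau s)\dd\tau.
\]
We have $\sum_k(z-Z_k)^{-1}=Mz^{M-1}/(z^M-Z^M)$ and $Z(\sigma')/Z(\sigma)=\ee^{s(1+\av{\p_\sigma Y})}$. Therefore \eqref{br} is equivalent to
\begin{equation}\label{eqY}
\p_tY=-i\,\ee^{-\sigma/\mu-2\re Y}\,\TT_\chi[\p_\sigma Y]^*\qquad\text{for }\sigma\in\operatorname{supp}\chi,
\end{equation}
where
\[
\TT_\chi[p](\sigma)\coloneqq\pv\int_\R\chi(\sigma')K(s,\av p)\frac{\mathrm d\sigma'}s,\qquad
K(s,w)\coloneqq\frac{M\lambda}{2\pi}\,\frac{s\,\ee^{\lambda s}}{\ee^{M(1+w)s}-1}.
\]
We write $\TT$ for $\TT_\chi$ with $\chi\equiv1$. The formula $\pv\int_\R\ee^{\beta s}(1-\ee^s)^{-1}\mathrm ds=\pi\cot\pi\beta$, $0<\beta<1$, and analytic continuation give
\begin{equation}\label{Tconst}
\TT[w]=-\frac12\,\varphi\Big(\frac\lambda{1+w}\Big),\qquad\text{where}\quad\varphi(x)\coloneqq x\cot\frac{\pi x}M,
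\end{equation}
for small constants $w\in\C$. We set
\[
\kappa\coloneqq\TT[0]=-\tfrac12\varphi(\lambda),\qquad\kappa_1\coloneqq\tfrac{\mathrm d}{\mathrm dw}\TT[w]\big|_{w=0}=\tfrac\lambda2\varphi'(\lambda)<0.
\]
Note that $\kappa>0$ if $M=3$, and $\kappa<0$ if $M\ge5$.

\subsection{Weighted estimates}

A \emph{weight of rate $\nu\le1$} is a positive function $\rho$ on $\R$ such that $\ln\rho$ is $\nu$-Lipschitz. For $k=0,1$ we set
\[
\|f\|_{k,\rho}\coloneqq\sup_{\sigma\in\R}\rho(\sigma)^{-1}\|f\|_{C^{k,\alpha}([\sigma-1,\sigma+1])},
\]
and we omit $\rho$ when $\rho\equiv1$. Thus $\|\cdot\|_0$ and $\|\cdot\|_1$ are the norms of $C^\alpha$ and $C^{1,\alpha}$. Whenever we absorb a weighted norm of a function in $C^\alpha$, we first replace $\rho$ by $\rho+\delta$, which has the same rate and makes the norm finite, and then let $\delta\to0$.

\begin{lemma}\label{lem_T}
There exists $r_0\in(0,1/30)$ such that $\TT$ is a bounded holomorphic map from a neighbourhood of $\{\|p\|_0\le r_0\}$ into $C^\alpha$, and the following holds for $\|p\|_0\le r_0$.
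\begin{enumerate}
\item[(i)] If $j\in\{1,2\}$ and the rates of $\rho_1,\dots,\rho_j$ add up to at most $5/8$, then
\[
\|D^j\TT[p](h_1,\dots,h_j)\|_{0,\rho_1\cdots\rho_j}\le C\|h_1\|_{0,\rho_1}\cdots\|h_j\|_{0,\rho_j}.
\]
\item[(ii)] The operator $L\coloneqq D\TT[0]$ is real, and
\begin{equation}\label{levy}
L(W')(\sigma)=\pv\int_\R k(s)\big(W(\sigma)-W(\sigma+s)\big)\dd s,\quad k(s)\coloneqq\frac{M^2\lambda\,\ee^{\lambda s}}{8\pi\sinh^2(Ms/2)}.
\end{equation}
If $|h'|\le\rho$, where $\rho$ has rate $1/2$, then $|Lh-\kappa_1h|\le C\rho$.
\item[(iii)] If $\chi$ is the cutoff function, then $J[p]\coloneqq\TT_\chi[p]-\chi\TT[p]$ is bounded and Lipschitz from $\{\|p\|_0\le r_0\}$ into the space with norm $\|\cdot\|_{1,\ee^{-5|\sigma|/8}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define the \emph{size} of a continuous kernel $\Phi(\sigma,\sigma')$, which is $C^1$ off the diagonal, to be the function $|\Phi|+\min(1,|s|)^{1-\alpha}|\nabla\Phi|$. The size of a product is at most the product of the sizes. Let $\mathcal I\Phi(\sigma)\coloneqq\pv\int\Phi(\sigma,\sigma')s^{-1}\mathrm d\sigma'$. We claim that
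\begin{equation}\label{sio}
\text{if $\Phi$ has size at most }\rho(\sigma)\ee^{-|s|/8},\text{ then }\|\mathcal I\Phi\|_{0,\rho}\le C.
\end{equation}
The claim is local in $\sigma$, and so we may take $\rho\equiv1$. Integrating the gradient bound shows that $\Phi$ is $C^\alpha$ near the diagonal. Let $\eta(s)$ be a smooth even cutoff which equals $1$ near $0$. Then $\mathcal I((1-\eta)\Phi)$ is bounded in $C^1$, and $\mathcal I(\eta\Phi)$ is bounded.

Let $|\sigma_1-\sigma_2|=h\le1$. Subtracting the constant $\Phi(\sigma_1,\sigma_1)$ from $\Phi$ does not change $\mathcal I(\eta\Phi)$. After this subtraction, the region $|\sigma'-\sigma_1|\le3h$ contributes $O(h^\alpha)$ to both $\mathcal I(\eta\Phi)(\sigma_1)$ and $\mathcal I(\eta\Phi)(\sigma_2)$. In the remaining region the $\sigma$-derivative of the integrand is $O(|\sigma'-\sigma_1|^{\alpha-2})$ for $\sigma$ between $\sigma_1$ and $\sigma_2$. Hence this region contributes $O(h^\alpha)$ to the difference, and \eqref{sio} follows.

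Since $\p_\sigma\av h=(\av h-h(\sigma))/s$ and $\p_{\sigma'}\av h=(h(\sigma')-\av h)/s$, the kernel $\av h$ has size at most $C\|h\|_{0,\rho}\,\rho(\sigma)\ee^{\nu|s|}$ if $\rho$ has rate $\nu$. Moreover, $K$ is holomorphic for $|w|\le1/30$. For such $w$ we have $M\re(1+w)-\lambda\ge4/5$, and so
\[
(1+|s|)\,|\p_s^jK(s,w)|\le C\ee^{-3|s|/4},\qquad j\le2.
\]
Expanding $K$ in powers of $w$, we see that $p\mapsto K(s,\av p)$ is holomorphic for small $\|p\|_0$, with values in the kernels of size $O(\ee^{-3|s|/4})$. The same holds for the $w$-derivatives of $K$. Now
\[
D^j\TT[p](h_1,\dots,h_j)=\mathcal I\big(\p_w^jK(s,\av p)\av{h_1}\cdots\av{h_j}\big),
\]
which also defines the left-hand side for unbounded $h_1,\dots,h_j$. Thus \eqref{sio} gives the holomorphy of $\TT$ and (i).

Formula \eqref{levy} follows from $\p_wK(s,0)=-s^2k(s)$. By \eqref{Tconst} we have $L1=\kappa_1$. The last claim of (ii) follows by applying (i) to $h-h(\sigma_0)$ with the weight $\rho(\sigma_0)\ee^{5|\sigma-\sigma_0|/8}$, and evaluating at $\sigma_0$.

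For (iii) we write $J[p]=\int\av{\chi'}K(s,\av p)\dd\sigma'$. The kernel $\av{\chi'}$ has bounded derivatives of all orders, and it vanishes unless $|\sigma|\le|s|+1$. Hence both $\av{\chi'}$ and $\p_\sigma\av{\chi'}$ have size at most $C\ee^{-5|\sigma|/8}\ee^{5|s|/8}$. Setting $\Phi_0\coloneqq K\p_\sigma\av{\chi'}-\av{\chi'}\p_sK$ and $\Phi_1\coloneqq\av{\chi'}\p_wK$, we obtain
\[
J[p]=\mathcal I(s\av{\chi'}K),\qquad \p_\sigma J[p]=\mathcal I(s\Phi_0)+\mathcal I(\Phi_1\av p)-p\,\mathcal I\Phi_1.
\]
By \eqref{sio}, $J$ is bounded and holomorphic with values in the required space. It is therefore Lipschitz on a smaller ball.
\end{proof}

In particular, if $\rho$ has rate $5/8$, then
\begin{equation}\label{taylor}
\|\TT[p]-\kappa-Lp\|_{0,\rho}\le C\|p\|_0\|p\|_{0,\rho},\qquad\|(D\TT[p]-L)h\|_{0,\rho}\le C\|p\|_0\|h\|_{0,\rho}.
\end{equation}

\subsection{Weak solutions}

The next lemma adapts a classical equivalence (see \cite{lns}) to our sheets.

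\begin{lemma}\label{lem_weak}
Suppose that $Y$, $\p_\sigma Y$ and $\p_tY$ are continuous on $\R\times[0,T]$, that $\|\p_\sigma Y(\cdot,t)\|_0\le r_0$ for all $t$, and that \eqref{eqY} holds. Then the branches are disjoint graphs over the radius, of class $C^{1,\alpha}$ away from the origin. The velocity \eqref{bs} is locally bounded, uniformly in $t$, and it is a weak solution of \eqref{euler} with vorticity $\omega$.
\end{lemma}

\begin{proof}
The first claim holds because $\p_\sigma\ln|Z|\ge1-r_0$. Given $z\ne0$, choose $\sigma$ such that $|Z(\sigma,t)|=|z|$, and write
\[
zv^*(z,t)=\frac M{2\pi i}\int_\R\frac{\lambda\ee^{\lambda\sigma'}\chi(\sigma')}{1-(Z(\sigma',t)/z)^M}\dd\sigma'.
\]
For $|s|\ge1$ the integrand is $O(\ee^{\lambda\sigma}\ee^{-3|s|/4})$. After a smooth cutoff and a dilation by $1/|z|$, the remaining part consists of Cauchy integrals of densities of size $O(\ee^{\lambda\sigma})$ in $C^\alpha$, over uniformly $C^{1,\alpha}$ arcs. By the Plemelj-Privalov theorem \cite{musk}, these are $O(\ee^{\lambda\sigma})$, they have continuous one-sided limits, and the mean of these limits is the principal value. Hence $|v(z,t)|\le C\ee^{\lambda\sigma}/|Z(\sigma,t)|$, which is locally bounded in $z$ since $\lambda>1+r_0$. Dominated convergence now gives $v\in C([0,T];L^2_{\rm loc})$.

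Let $f\coloneqq v^*$, so that $\bar\p f=\omega/2i$. This says that $\operatorname{div}v=0$ and $\operatorname{curl}v=\omega$. Let $v_{\rm av}$ denote the mean of the one-sided limits. The jump of $f^2$ equals $2v_{\rm av}^*$ times the jump of $f$, and so $\bar\p(f^2)=-iv_{\rm av}^*\omega$. This identity also holds across the origin and the end points, since $f$ is locally bounded and $\omega$ has no atoms. Consequently
\[
\operatorname{curl}\operatorname{div}(v\otimes v)=-2\im\bar\p^2(f^2)=\operatorname{div}(v_{\rm av}\omega).
\]
By \eqref{br} the points $Z_k(\Gamma,t)$ move with velocity $v_{\rm av}$, and so $\p_t\omega+\operatorname{div}(v_{\rm av}\omega)=0$. Thus $\operatorname{curl}(\p_tv+\operatorname{div}(v\otimes v))=0$. This is the weak formulation, since every divergence-free test field has a compactly supported stream function.
\end{proof}

\section{Self-similar roll-up}\label{sec_ss}

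In this section we prove Theorem~\ref{thm_ss}. We take $\chi\equiv1$ and assume that $\mu\kappa>0$, that is, $\mu>0$ if $M=3$ and $\mu<0$ if $M\ge5$. We set
\[
\ve\coloneqq|\mu|^{-1/2},\qquad\xi\coloneqq\sigma-\mu\ln t,\qquad x\coloneqq\xi/\mu,
\]
and assume that $\ve$ is small. Note that $\ee^x=\zeta$, and that $t\to0$ corresponds to $x\to+\infty$. Primes and H\"older norms refer to the variable $\xi$.

For $Y=Y(\xi)$, let
\begin{equation}\label{defb}
p\coloneqq Y',\qquad b\coloneqq\mu^{-1}\ee^{-x-2\re Y}.
\end{equation}
Then \eqref{eqY} and the derivative of \eqref{defb} give the system
\begin{equation}\label{system}
p=ib\,\TT[p]^*,\qquad b'=-b\,\big(\mu^{-1}+2\re p\big).
\end{equation}

\subsection{Reduction to a logistic equation}

Let $b$ be real with $\|b\|_0$ small. By Lemma~\ref{lem_T} and the contraction principle, the first equation in \eqref{system} has a unique solution $p=P[b]$ with $\|p\|_0\le r_0$. The map $P$ is smooth and commutes with translations. Subtracting two such equations gives
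\begin{equation}\label{Plip}
\|P[b]-P[\tilde b]\|_{0,\rho}\le C\|b-\tilde b\|_{0,\rho}
\end{equation}
for every weight of rate $1/2$.

Let $q_0\coloneqq2|\kappa\kappa_1|$, which is bounded above and below independently of $\mu$. Let $\mathcal K$ be the set of $b\in C^1(\R)$ such that
\[
0<b\sgn\mu\le(2/q_0)^{1/2}\ve,\qquad|b'|\le\ve^2|b|.
\]
For such $b$ the function $|b|$ is a weight of rate $\ve^2$. We define
\[
E[b]\coloneqq\frac{\im\TT[P[b]]}b-\kappa\kappa_1.
\]
Since $\re p=b\im\TT[p]$, the system \eqref{system} reduces to
\begin{equation}\label{logistic}
b'=-b\,\big(\mu^{-1}+2(\kappa\kappa_1+E[b])\,b^2\big).
\end{equation}

\begin{lemma}\label{lem_E}
If $b\in\mathcal K$ then $|E[b]|\le C\ve$. Suppose also that $\tilde b\in\mathcal K$, that $\ell\coloneqq\ln(b/\tilde b)$ is bounded, and that $|\ell|+|\mu\ell'|\le\rho$ for a weight $\rho$ of rate $1/4$. Then $|E[b]-E[\tilde b]|\le C\ve\rho$.
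\end{lemma}

\begin{proof}
Let $p=P[b]$. The equation for $p$ gives $\|p\|_{0,|b|}\le C$ and $\|p\|_0\le C\ve$. Since $p-i\kappa b=ib(\TT[p]-\kappa)^*$, it follows that
\begin{equation}\label{pfirst}
\|p-i\kappa b\|_{0,|b|}\le C\ve.
\end{equation}
By \eqref{taylor} and Lemma~\ref{lem_T}(ii),
\[
\TT[p]=\kappa+i\kappa Lb+O(\ve|b|)=\kappa+i\kappa\kappa_1b+O(\ve|b|).
\]
This proves the first claim.

For the second claim, observe that $\tilde b\,\ee^{\tau\ell}\in\mathcal K$ for $\tau\in[0,1]$. We denote this function again by $b$, and we use a dot for $\p_\tau$. Then $\dot b=\ell b$ and
\[
\dot p=\ell p+ib\,(D\TT[p]\dot p)^*.
\]
Lemma~\ref{lem_T}(i) gives $\|\dot p\|_{0,\rho|b|}\le C$. Using \eqref{pfirst} we then obtain $\|\dot p-i\kappa\ell b\|_{0,\rho|b|}\le C\ve$. As $|(\ell b)'|\le C\ve^2\rho|b|$, \eqref{taylor} and Lemma~\ref{lem_T}(ii) yield $D\TT[p]\dot p=i\kappa\kappa_1\ell b+O(\ve\rho|b|)$. The leading terms therefore cancel in
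\[
\dot E=\frac{\im(D\TT[p]\dot p)}b-\ell\,\frac{\im\TT[p]}b=O(\ve\rho).
\]
It remains to integrate in $\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_ss}}

\noindent\texttt{Step 1.} We solve \eqref{logistic}.

Write $b=\ve y^{-1/2}\sgn\mu$. Since $\kappa\kappa_1\sgn\mu=-q_0/2$, equation \eqref{logistic} becomes
\[
y_x=2y-2q_0+4E[b]\sgn\mu.
\]
We look for a solution of the form $y=\beta\ee^{2x}+q(x)$, where $\beta\in[1,\ee^2]$ is a parameter and
\begin{equation}\label{fixq}
q(x)=q_0-4\sgn\mu\int_x^\infty\ee^{2(x-x')}E[b](x')\dd x'.
\end{equation}
Consider the closed ball of $C^1$ functions with $\sup(|q-q_0|+|q_x|)\le q_0/2$. For $q$ in this ball we have $y\ge q_0/2$ and $|y_x|\le2y$, and so $b\in\mathcal K$. Two pairs $(\beta,q)$ and $(\tilde\beta,\tilde q)$ give $\ell=-\frac12\ln(y/\tilde y)$, and
\begin{equation}\label{ell}
|\ell|+|\ell_x|\le C\big(|\beta-\tilde\beta|\min(1,\ee^{2x})+|q-\tilde q|+|q_x-\tilde q_x|\big).
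\end{equation}
We take $\beta=\tilde\beta=1$ and apply Lemma~\ref{lem_E} with a constant weight. It shows that the right-hand side of \eqref{fixq} maps the ball into itself and has Lipschitz constant $O(\ve)$. We thus obtain a solution $(b,p)$ of \eqref{system} with $b\in\mathcal K$ and $|b|\le\ve\ee^{-x}$.

We record some regularity properties. Since $\|\im\TT[p]\|_0\le C\ve$, we have $\|\re p\|_0\le C\ve^2$, and hence $\|b'\|_0\le C\ve^3$. Applying \eqref{Plip} and Lemma~\ref{lem_T}(i) to translates gives
\begin{equation}\label{reg}
\|p\|_0\le C\ve,\qquad\|p'\|_0\le C\ve^3,\qquad\|\TT[p]\|_1\le C,\qquad|b'|+|b''|\le C\ve^2|b|.
\end{equation}
Moreover $\im p=b\re\TT[p]=b(\kappa+O(\ve))>0$.

\noindent\texttt{Step 2.} We show that the solution converges exponentially as $x\to-\infty$.

For $h\in[0,1]$ the pair $(\tilde\beta,\tilde q)=(\ee^{2h},q(\cdot+h))$ also solves \eqref{fixq}. Let $\rho\coloneqq\delta+\min(1,\ee^x)$, which has rate $\ve^2$ as a function of $\xi$, and let
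\[
d\coloneqq\sup\big(|q-\tilde q|+|q_x-\tilde q_x|\big)/\rho<\infty.
\]
By \eqref{ell} and Lemma~\ref{lem_E}, $|E[b]-E[\tilde b]|\le C\ve(1+d)\rho$. Since $\rho(x')\le\ee^{x'-x}\rho(x)$ for $x'\ge x$, equation \eqref{fixq} gives $d\le C\ve(1+d)$. Letting $\delta\to0$ we obtain
\[
|q(x+h)-q(x)|+|q_x(x+h)-q_x(x)|\le C\ve\ee^x,\qquad h\in[0,1].
\]
Thus $q$ and $q_x$ converge as $x\to-\infty$, with error $O(\ee^x)$. The limit of $q_x$ is $0$, because $q$ is bounded. It follows that $|b-b_\infty|+|b'|\le C\ee^x$ for a constant $b_\infty\ne0$. By uniqueness, $p_\infty\coloneqq P[b_\infty]$ is constant, and \eqref{Plip} gives $|p-p_\infty|\le C\ee^x$. Passing to the limit in \eqref{system},
\begin{equation}\label{equil}
p_\infty=ib_\infty\TT[p_\infty]^*,\qquad\re p_\infty=-\frac1{2\mu},\qquad0<\im p_\infty\le C\ve.
\end{equation}

\noindent\texttt{Step 3.} We recover the sheet and identify its limit.

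Since $|p|\le C\ve\ee^{-x}$, the function $p$ has a primitive $Y$ that vanishes at $x=+\infty$. By \eqref{system}, $\mu b\,\ee^{x+2\re Y}$ is a positive constant. A translation in $\xi$ makes this constant equal to $1$, and changes the above exponential bounds only by a factor $C_\mu$. Then \eqref{defb} holds, and so $Y(\sigma-\mu\ln t)$ solves \eqref{eqY}.

We have $|Y|+|Y'|\le C_\mu\ee^{-x}$, which gives \eqref{rays} and the first part of \eqref{asymp}. By \eqref{eqY}, $\p_tY$ also extends continuously to $t=0$. Thus Lemma~\ref{lem_weak} applies. The regularity and monotonicity claims follow from Step 1.

By Step 2, $Y=p_\infty\xi+Y_\infty+O(\ee^x)$ in $C^1$ for some $Y_\infty\in\C$. By \eqref{equil} we can write
\[
1+p_\infty=\frac\lambda2\,\frac{a+i}a\qquad\text{with}\quad a\ge c/\ve.
\]
We set $g\coloneqq\mu b_\infty=\ee^{-2\re Y_\infty}$. Since $\ee^{\lambda\xi}=\Gamma/t^{2\mu-1}$, the function $\ee^{\sigma+p_\infty\xi+Y_\infty}$ is exactly \eqref{alex} for some $\theta_0$. This gives the second part of \eqref{asymp}.

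Finally, $\lambda/(1+p_\infty)=iA$, and so \eqref{Tconst} gives $\TT[p_\infty]=-\frac A2\coth(\pi A/M)$. The first equation in \eqref{equil} therefore reads
\[
2a^2g\coth(\pi A/M)=2a\mu(a+i)\,p_\infty^*=(2\mu-1)(a^2+1)-2a\mu(a+i),
\]
which is \eqref{constraint}. Thus each large $|\mu|$ of the given sign produces a solution of \eqref{constraint} with $a\ge c|\mu|^{1/2}$. By Proposition~\ref{prop_mu}, $\mu$ is an injective and unbounded function of $a$ for large $a$, with this sign. Hence every sufficiently large $a$ is obtained. \qed

\section{Compactly supported sheets}\label{sec_loc}

Here we prove Theorem~\ref{thm_main}. We let $M=3$ and $\mu>0$ be large, $\chi$ be the cutoff function, and $T\le1$. We denote the solution of Section~\ref{sec_ss} by $Y_0(\sigma,t)$, and we set
\[
p_0\coloneqq\p_\sigma Y_0,\qquad G\coloneqq\ee^{-\sigma/\mu-2\re Y_0}=\frac{\mu\,b(\xi)}t,\qquad\fa\coloneqq\chi G.
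\]
These functions are continuous on $\R\times[0,\infty)$. By \eqref{reg} and the bound $b\le C_\mu\ee^{-x}$,
\begin{equation}\label{coef}
G\le C_\mu\ee^{-\sigma/\mu},\qquad|\p_\sigma^jG|\le C\ve^2G,\qquad|\p^j_\sigma\fa|\le C\ve^2\fa+C_\mu,\qquad j=1,2.
\end{equation}
All functions of $(\sigma,t)$ below are continuous, and their norms include the supremum over $t$.

\subsection{The equation for the correction}

We look for a solution of the form $Y=Y_0+W$, where $W=\ee^{\sigma/2}V$ vanishes for $\sigma\ge1$. Let
\[
F[W]\coloneqq-i\ee^{-2\re W}\TT[p_0+\p_\sigma W]^*,
\]
so that $\p_tY_0=GF[0]$. We define
\begin{align*}
\AAA V&\coloneqq\ee^{-\sigma/2}DF[0]W=-i\ee^{-\sigma/2}\big(D\TT[p_0]\p_\sigma W\big)^*+2i\,\TT[p_0]^*\re V,\\
\mathcal N[V]&\coloneqq\ee^{-\sigma/2}\big(F[W]-F[0]-DF[0]W\big),\\
\mathcal S[V]&\coloneqq\ee^{-\sigma/2}\chi(\sigma-1)\,G\,\Big((\chi(\sigma)-1)F[0]-i\ee^{-2\re W}J[p_0+\p_\sigma W]^*\Big).
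\end{align*}
Since $\chi(\sigma-1)=1$ on the support of $\chi$, equation \eqref{eqY} follows from
\begin{equation}\label{eqV}
\p_tV=\fa\,\big(\AAA V+\mathcal N[V]\big)+\mathcal S[V].
\end{equation}

Let $\|V\|_\star\coloneqq\|V\|_{1,\ee^{-\sigma/4}}$. This is comparable to $\|W\|_{1,\ee^{\sigma/4}}$, and it controls $\|W\|_1$ because of the support condition. Suppose that $\|V\|_\star$ and $\|\widetilde V\|_\star$ are small. Lemma~\ref{lem_T}(i), with $\rho_1=\rho_2=\ee^{\sigma/4}$, gives
\begin{equation}\label{estN}
\|\mathcal N[V]-\mathcal N[\widetilde V]\|_0\le C\big(\|V\|_\star+\|\widetilde V\|_\star\big)\|V-\widetilde V\|_\star,\qquad\mathcal N[0]=0.
\end{equation}
Lemma~\ref{lem_T}(iii), \eqref{reg}, \eqref{coef} and the inequality $1/2+1/\mu\le5/8$ give
\begin{equation}\label{estS}
\|\mathcal S[V]\|_1\le C_\mu,\qquad\|\mathcal S[V]-\mathcal S[\widetilde V]\|_1\le C_\mu\|V-\widetilde V\|_\star.
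\end{equation}
For all $V$, with no support condition, and all weights of rate $1/8$, Lemma~\ref{lem_T}(i) also gives
\begin{equation}\label{estA}
\|\AAA V\|_{0,\rho}\le C\|V\|_{1,\rho}.
\end{equation}

We now isolate the principal part of $\AAA$. Let
\[
\Lambda V(\sigma)\coloneqq V(\sigma)+\pv\int_\R k(s)\ee^{s/2}\big(V(\sigma)-V(\sigma+s)\big)\dd s.
\]
By \eqref{levy}, $\Lambda V$ differs from $\ee^{-\sigma/2}L\p_\sigma(\ee^{\sigma/2}V)$ by a bounded constant multiple of $V$. Hence $\|\Lambda V\|_0\le C\|V\|_1$, and \eqref{taylor} shows that
\begin{equation}\label{split}
\AAA V=-i(\Lambda V)^*+RV,\qquad\|RV\|_0\le C\ve\|V\|_1+C\|V\|_0.
\end{equation}

\subsection{A Schauder estimate}

The coefficient $\fa$ is unbounded near the centre and vanishes at the tip. We need an estimate that is insensitive to both features. Its proof uses a lower bound for $\Lambda$ at a maximum, in the spirit of Constantin and Vicol \cite{cv}.

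\begin{lemma}\label{lem_schauder}
If $\ve$ is small, and $T$ is small depending on $\mu$, then the problem
\[
\p_tu+\fa\Lambda u=\fa f_1+f_2\quad\text{on }\R\times[0,T],\qquad u(\cdot,0)=u_0,
\]
has a unique solution with $\|u\|_1<\infty$ whenever the right-hand side below is finite, and
\begin{equation}\label{schauder}
\|u\|_1\le C\big(\|u_0\|_1+\|f_1\|_0+T\|f_2\|_1\big).
\end{equation}
The same holds for the equation $\p_tu-\fa\Lambda u=\fa f_1+f_2$ with data at $t=T$.
\end{lemma}

\begin{proof}
We treat the forward problem with real data, as the backward problem is identical after reversing time.

\noindent\texttt{Step 1.} We prove a maximum principle.

Let $l\ge1$ and $0<h\le1/l$, and let $Bu(\sigma)$ denote the mean of $u$ over $[\sigma-lh,\sigma+lh]$. Let $m$ be either $0$ or $c/(lh)$. Since $k(s)\ee^{s/2}\ge c/s^2$ for $|s|\le1$, we have
\[
(\Lambda+mB)u=(1+m)u+\pv\int\tilde k(s)\big(u-u(\cdot+s)\big)\dd s\qquad\text{with }\tilde k\ge0.
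\]
We claim that, if $\|u\|_1<\infty$ and $|\p_tu+\fa(\Lambda+mB)u|\le\fa c_1+c_2$ for constants $c_1,c_2$, then
\begin{equation}\label{mp}
|u|\le\sup|u(\cdot,0)|+\frac{c_1}{1+m}+tc_2.
\end{equation}
Indeed, $\Lambda\ee^{\pm\eta\sigma}=(1+O(\eta))\ee^{\pm\eta\sigma}$, and so $(\Lambda+mB)\cosh\eta\sigma\ge0$ for small $\eta>0$. Subtract from $\pm u$ both the right-hand side of \eqref{mp} and $\delta(t+\cosh\eta\sigma)$. The difference is a strict subsolution which tends to $-\infty$ as $|\sigma|\to\infty$, and so it cannot have a positive maximum. Letting $\delta\to0$ gives \eqref{mp}. Taking $m=0$ we obtain uniqueness, as well as the bound \eqref{schauder} for $\sup|u|$.

\noindent\texttt{Step 2.} We prove \eqref{schauder} for solutions with $\|u\|_1<\infty$.

Let $\Delta_hu\coloneqq u(\cdot+h)-2u+u(\cdot-h)$ and $f\coloneqq f_1-\Lambda u$, so that $\p_tu=\fa f+f_2$. We have
\[
\Delta_h(\fa f)-\fa\Delta_hf=f\Delta_h\fa+\sum_\pm\big(\fa(\cdot\pm h)-\fa\big)\big(f(\cdot\pm h)-f\big).
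\]
By \eqref{coef} and Gronwall's inequality, this is at most $C(\ve^2\fa+C_\mu)h^{1+\alpha}\|f\|_0$ in absolute value. Moreover,
\[
B\Delta_hu(\sigma)=\frac1{2lh}\int_{-h}^h(h-|s|)\big(\p_\sigma u(\sigma+lh+s)-\p_\sigma u(\sigma-lh+s)\big)\dd s,
\]
and so $|B\Delta_hu|\le Cl^{\alpha-1}h^{1+\alpha}\|u\|_1$. We apply \eqref{mp} to $\Delta_hu$ with $m=c/(lh)$. For $h\le1/l$ this gives
\[
\frac{|\Delta_hu|}{h^{1+\alpha}}\le C\big(\|u_0\|_1+l\|f_1\|_0+T\|f_2\|_1\big)+C\big(l^{\alpha-1}+\ve^2+C_\mu T\big)\big(\|u\|_1+\|f_1\|_0\big).
\]
For $h\ge1/l$ the left-hand side is at most $4l^{1+\alpha}\sup|u|$. Recall that $\|u\|_1$ is comparable to $\sup|u|+\sup_{h>0}\sup_{\sigma,t}h^{-1-\alpha}|\Delta_hu|$. We obtain \eqref{schauder} by taking $l$ large, then $\ve$ small, and then $T$ small.

\noindent\texttt{Step 3.} We prove existence.

Steps 1 and 2 use only the nonnegativity of $\fa$ and the last bound in \eqref{coef}. They therefore apply uniformly to
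\[
\fa_j(\sigma,t)\coloneqq\fa(\sigma,t+1/j)+1/j,\qquad j\ge1,
\]
and to all convex combinations of $\fa_j$ and $1$.

For the coefficient $1$, the semigroup $\ee^{-t\Lambda}$ is given by convolution with finite measures. Hence there is a solution for data that are smooth in $\sigma$, and for general data by mollification and \eqref{schauder}. Each $\fa_j$ is bounded above and below. Thus the method of continuity, in the space with norm $\|u\|_1+\|\p_tu\|_0$, gives a solution for the coefficient $\fa_j$. These solutions satisfy \eqref{schauder} uniformly, and their time derivatives are locally bounded. A subsequence converges to the required solution by the Arzel\`a-Ascoli theorem.
\end{proof}

Consider now the complex equation
\begin{equation}\label{model}
\p_tH=-i\fa(\Lambda H)^*+\fa f_1+f_2.
\end{equation}
It decouples into a backward equation for $\re H-\im H$ and a forward equation for $\re H+\im H$, both of the type treated in Lemma~\ref{lem_schauder}. We solve the first with zero data at $t=T$. We then solve the second, taking as initial datum the value of $\re H-\im H$ at $t=0$. Finally we set $H(\cdot,t)\coloneqq H(\cdot,T)$ for $t>T$.

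This defines a real-linear map $(f_1,f_2)\mapsto H$ such that $\im H(\cdot,0)=0$. If $f_2$ vanishes for $\sigma\ge1$, then so does $H$. Since $t\fa/\mu\le b\le1$, we have
\begin{equation}\label{estH}
\|H\|_X\coloneqq\|H\|_1+\big\|\mu^{-1}t\,\p_tH\big\|_{L^\infty}\le C\big(\|f_1\|_0+T\|f_2\|_1\big).
\end{equation}
We let $X$ be the Banach space of continuous functions on $\R\times[0,\infty)$ that vanish for $\sigma\ge1$ and have finite norm $\|\cdot\|_X$.

\subsection{Low frequencies along the scaling group}

The last term in \eqref{split} is not small. To deal with it we use the scaling group
\[
(\mathcal D_su)(\sigma,t)\coloneqq u(\sigma+s,\ee^{s/\mu}t).
\]
It preserves $\xi$, and its generator is $\mathcal D\coloneqq\p_\sigma+\mu^{-1}t\,\p_t$. It commutes with $\AAA$ and $R$. Since $\mathcal D_sG=\ee^{-s/\mu}G$, it also commutes with $u\mapsto\int_0^tGu\dd t'$.

Fix real even Schwartz functions $\psi,\tilde\psi$ such that $\int\psi=1$, the Fourier transform of $\psi$ is supported in $[-1,1]$, and $\tilde\psi*\psi=\psi$. For $n\ge1$ let
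\[
\Pi\coloneqq\int_\R n\psi(ns)\,\mathcal D_s\dd s,\qquad\widetilde\Pi\coloneqq\int_\R n\tilde\psi(ns)\,\mathcal D_s\dd s,
\]
so that $\widetilde\Pi\Pi=\Pi$. For $H\in X$ we have $\|\Pi H\|_1\le C\|H\|_1$ and $|H-\Pi H|\le C\|H\|_X/n$. Interpolation gives $\|H-\Pi H\|_0\le Cn^{\alpha-1}\|H\|_X$. Hence, by \eqref{split},
\begin{equation}\label{high}
\|R(H-\Pi H)\|_0\le C\big(\ve+n^{\alpha-1}\big)\|H\|_X.
\end{equation}

The remaining term $R\Pi H$ will be treated by solving the full linearized equation forward in time. For $N\ge1$ we define
\[
\vartheta(\xi)\coloneqq\int_\xi^\infty b(\xi')\dd\xi'=\int_0^tG(\sigma,t')\dd t',\qquad\varpi\coloneqq\ee^{N\vartheta}-1.
\]
The function $\varpi(\xi)$ is decreasing, and it tends to $0$ as $\xi\to+\infty$. Since $b'\ge-\ve^2b$, we have $b\le\ve^2\vartheta$. Therefore
\begin{equation}\label{varpi}
\frac{|\varpi'|}{N\varpi}=\frac{b\,\ee^{N\vartheta}}\varpi\le b+\frac b{N\vartheta}\le C\ve.
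\end{equation}
For each $t>0$ we regard $\varpi(\sigma-\mu\ln t)$ as a weight in $\sigma$.

\begin{lemma}\label{lem_low}
Given $n$, there exist $N$ and $\ve_0>0$ such that the following holds for $\ve\le\ve_0$. The weight $\varpi$ has rate $1/8$. If $\widetilde\Pi f=f$ and $\|f\|_0<\infty$, then the problem
\[
\p_tU=G\,(\AAA U+f)\quad\text{on }\R\times[0,\infty),\qquad U(\cdot,0)=0,
\]
has a solution which depends real-linearly on $f$ and satisfies $\|U\|_{1,\varpi}\le\|f\|_0$.
\end{lemma}

\begin{proof}
By \eqref{varpi}, the weight has rate $1/8$ once $N\ve$ is small. We work in the Banach space of functions with $\widetilde\Pi U=U$ and $\|U\|_{1,\varpi}<\infty$. For such $U$ let
\[
h\coloneqq\AAA U+f,\qquad U^\sharp\coloneqq\int_0^tGh\dd t',\qquad d\coloneqq\|U\|_{1,\varpi}+\|f\|_0.
\]
The commutation properties give $\widetilde\Pi U^\sharp=U^\sharp$. By \eqref{estA} we have $\|h\|_{0,\ee^{N\vartheta}}\le Cd$. Since $\int_0^tG\ee^{N\vartheta}\dd t'=\varpi/N$, it follows that
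\[
\|U^\sharp\|_{0,\varpi}\le Cd/N.
\]
The maps $\mathcal D_s$ are isometries for this norm, and so
\[
\|\mathcal DU^\sharp\|_{0,\varpi}=\|\mathcal D\widetilde\Pi U^\sharp\|_{0,\varpi}\le Cn\|U^\sharp\|_{0,\varpi}\le Cnd/N.
\]
Now $\p_\sigma U^\sharp=\mathcal DU^\sharp-bh$, and $\|bh\|_{0,\varpi}\le C\ve d$ by \eqref{varpi}. Thus
\[
\|U^\sharp\|_{1,\varpi}\le C\big(n/N+\ve\big)\big(\|U\|_{1,\varpi}+\|f\|_0\big).
\]
We choose $N$, and then $\ve_0$, so that the factor in front is at most $1/2$. The affine map $U\mapsto U^\sharp$ is then a contraction, and its fixed point is the required solution. It vanishes at $t=0$, together with $\p_\sigma U$, because $\varpi\to0$ as $t\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_main}}

\noindent\texttt{Step 1.} We reduce \eqref{eqV} to a fixed point problem.

Given $H\in X$, let $U$ be given by Lemma~\ref{lem_low} with $f\coloneqq R\Pi H$. This is allowed, since $\widetilde\Pi f=f$ and $\|f\|_0\le C\|H\|_X$. We set
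\[
V\coloneqq H+\chi U,
\]
and we let $H^\sharp\in X$ be the solution of \eqref{model} constructed above, with
\[
f_1\coloneqq R(H-\Pi H)-\AAA\big((1-\chi)U\big)+\mathcal N[V],\qquad f_2\coloneqq\mathcal S[V].
\]
Suppose that $H^\sharp=H$. Then, by \eqref{split}, for $t\le T$ we have
\begin{align*}
\p_tH&=\fa\Big(\AAA H-R\Pi H-\AAA\big((1-\chi)U\big)+\mathcal N[V]\Big)+\mathcal S[V],\\
\p_t(\chi U)&=\fa\big(\AAA U+R\Pi H\big).
\end{align*}
The sum of these equations is \eqref{eqV}.

\noindent\texttt{Step 2.} We show that $H\mapsto H^\sharp$ is a contraction.

In this step the norms of $V$, $\chi U$, $(1-\chi)U$, $f_1$ and $f_2$ are taken over $t\in[0,T]$. For such $t$ we have $\xi\ge\sigma$, and so $\varpi(\xi)\le\varpi(\sigma)\le C_\mu\ee^{-\sigma/8}$ for $\sigma\le1$. Hence
\begin{equation}\label{estV}
\|V\|_\star\le C_\mu\|H\|_X.
\end{equation}
On the other hand, $1-\chi$ vanishes for $\sigma\le-1$. Thus
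\[
\|(1-\chi)U\|_1\le C\delta_T\|H\|_X,\qquad\delta_T\coloneqq\varpi(-2-\mu\ln T),
\]
and $\delta_T\to0$ as $T\to0$. Both $U$ and $V$ depend linearly on $H$.

Suppose that $\|H\|_X,\|\widetilde H\|_X\le r$, where $r$ is small depending on $\mu$. Combining the last two bounds with \eqref{estN}, \eqref{estS}, \eqref{estA}, \eqref{estH} and \eqref{high}, we obtain
\[
\|H^\sharp-\widetilde H^\sharp\|_X\le\Big(C\big(n^{\alpha-1}+\ve+\delta_T\big)+C_\mu(r+T)\Big)\|H-\widetilde H\|_X.
\]
Moreover $\|H^\sharp\|_X\le C_\mu T$ if $H=0$. Here $C$ does not depend on $n$, $N$, $\mu$ or $T$.

We first fix $n$ large, and let $N$ be given by Lemma~\ref{lem_low}. We then let $\ve$ be any sufficiently small number, which by Proposition~\ref{prop_mu} covers all sufficiently large $a$. Finally we choose $r$, and then $T$, small depending on $\mu$. With these choices, $H\mapsto H^\sharp$ maps the ball of radius $r$ in $X$ into itself and has Lipschitz constant at most $1/2$. Its fixed point satisfies $\|H\|_X\le C_\mu T$.

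\noindent\texttt{Step 3.} We verify the claims of the theorem.

The function $Y=Y_0+W$, where $W=\ee^{\sigma/2}V$, solves \eqref{eqY} on $[0,T]$. By \eqref{estV},
\begin{equation}\label{Wfinal}
\|W\|_{1,\ee^{\sigma/4}}\le C_\mu T.
\end{equation}
For small $T$ it follows that $\|\p_\sigma Y\|_0\le r_0$. The sheet is the image of $\{\sigma<0\}$, and $\Gamma_1=\Gamma(0)<\infty$. Lemma~\ref{lem_weak} gives (ii) and shows that $v$ is a weak solution. It is bounded, since it is locally bounded and $\omega$ is a finite measure with compact support.

At $t=0$ both $Y_0$ and $U$ vanish, and $H$ is real. Thus $Y(\cdot,0)=\ee^{\sigma/2}H(\cdot,0)$ is real, and it is $O(\ee^{\sigma/2})$ together with its derivative. The initial sheet is therefore straight, with
\[
r=\ee^{\sigma+Y(\sigma,0)},\qquad\gamma_0=\frac{\lambda\ee^{\lambda\sigma}\chi(\sigma)}{r\,(1+\p_\sigma Y(\sigma,0))}.
\]
This proves (i).

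Finally, let $t\in(0,T]$ and $\Gamma\le t^{2\mu-1}/8$. Then $\sigma\le-1$, $\Gamma=\ee^{\lambda\sigma}$ and $\zeta\le1$. Moreover $\ee^{\sigma/4}\le\ee^{\sigma/\mu}/t=\zeta$. Claim (iii) now follows from \eqref{Wfinal} and the second part of \eqref{asymp}. \qed

\section*{Appendix}

Here we verify Proposition~\ref{prop_mu}. Let $\beta\coloneqq4\pi a/(M(1+a^2))$. Then $2\pi A/M=-\beta(1+ai)$, and so
\[
\coth\frac{\pi A}M=\frac{-\sinh\beta+i\sin a\beta}{\cosh\beta-\cos a\beta}.
\]
Since $|\sin a\beta|<a\sinh\beta$, the real and imaginary parts of \eqref{constraint} have the unique solution
\[
g=\frac{(1+a^2)(\cosh\beta-\cos a\beta)}{2a\,(a\sinh\beta-\sin a\beta)}>0,\qquad
\mu=-\frac{(1+a^2)\sin a\beta}{2\,(a\sinh\beta-\sin a\beta)}.
\]
If $M\ge4$, then $0<a\beta<\pi$, and so $\mu<0$. If $M\in\{1,2\}$, then $a\beta=4\pi/M-\beta/a$ gives
\[
-a^2\sin a\beta=a^2\sin(\beta/a)\le a\beta<a\sinh\beta,
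\]
which is equivalent to $\mu<1/2$.

Finally, $\mu/a^2$ is an analytic function of $a^{-2}$ near $0$. Its value at $0$ is
\[
-\frac{\sin(4\pi/M)}{2\,\big(4\pi/M-\sin(4\pi/M)\big)},
\]
which is positive for $M=3$ and negative for $M\ge5$. In these cases $\mu$ is therefore strictly monotone for large $a$.

\end{document}
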